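\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\cx}{{\mathbb C}}
\newcommand{\oP}{{\mathbb P}}
\newcommand{\oN}{{\mathbb N}}
\newcommand{\oD}{{\mathbb D}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\diag}{\operatorname{diag}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
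\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Singularities of moduli spaces of instantons]{Singularities of moduli spaces of instanton bundles on a projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that the moduli space of rank $2$ instanton bundles of charge $k$ on $\oP^3$ is singular for all $k$ outside a set of density zero.
\end{abstract}

\subjclass{14D20, 14J60, 53C28, 14H70}

\maketitle
\thispagestyle{empty}

A conjecture dating from the late 1970s (cf.\ \cite{Hart,CTT}) asserts that the moduli scheme $\sI(k)$ of instanton bundles of charge $k$ on $\oP^3$ is smooth and irreducible of dimension $8k-3$. By an instanton bundle we mean a rank $2$ vector bundle $E$ with $c_1=0$, $c_2=k$ and $H^0(E)=H^1(E(-2))=0$. Irreducibility has been proved by Tikhomirov \cite{Tik}, and smoothness is known for $k\leq 5$ \cite{LP,KO,CTT}. A proof of smoothness for all $k$ was published by Jardim and Verbitsky \cite{JV}. They deduce it from the assertion that framed instantons of rank $r$ and charge $k$ form a manifold of dimension $4rk$. This assertion, however, fails for an elementary reason when $r=4$ (Example \ref{rank4}), so that the original question still requires an answer.

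We prove here that the smoothness conjecture is false. For every large $m$ and every sufficiently large multiple $k$ of $m$, the scheme $\sI(k)$ has singular points, and the excess dimension of the tangent space at such points is unbounded (Theorem \ref{main}). In particular the rank $2$ statement of \cite{JV} does not hold either.

Our point of view has a parallel in the work of Bielawski and Peternell \cite{BP} on Hilbert schemes of space curves. They replace a curve by the family of its plane sections, regard this family as a section of a twistor fibration, and read the geometry of the Hilbert scheme from the normal bundle of the section and the Kronecker module attached to it. An instanton, restricted to a pencil of planes, is likewise a section of a twistor fibration. We build such sections out of chains of Kronecker modules. It turns out that the first few modules of a chain determine a direct summand of the normal bundle, and that this summand can have arbitrarily negative quotients. The remaining task is to complete a prescribed beginning to a chain of finite length.

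Section 1 sets up the twistor description. In Section 2 we introduce the chains and compute the summand. Section 3 provides an explicit infinite chain and a method of closing up nearby chains. The singular points are constructed in the last section.

\section{Instanton bundles as sections of a twistor space}

Let $[x,y,z_0,z_1]$ be coordinates on $\oP^3=\oP^3_\cx$ and let $\ell$ be the line $z_0=z_1=0$. The planes containing $\ell$ form a $\oP^1$ with affine coordinate $\zeta=z_0/z_1$. We write sections of $\sO_{\oP^1}(d)$ as polynomials in $\zeta$ of degree at most $d$. A map between vector spaces is called a {\em pencil} if its entries are sections of $\sO_{\oP^1}(1)$.

\begin{definition} Let $U$ and $W$ be vector spaces of dimensions $k$ and $r$. An {\em ADHM datum} consists of pencils $A,B:U\to U$, $I:W\to U$, $J:U\to W$ such that $[A,B]+IJ=0$. It defines a complex on $\oP^3$
\begin{equation} U\otimes\sO(-1)\stackrel{\alpha}{\longrightarrow}(U\oplus U\oplus W)\otimes\sO\stackrel{\beta}{\longrightarrow}U\otimes\sO(1),\label{monad}\end{equation}
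where $\alpha=(A-x,\,B-y,\,J)^T$ and $\beta=(y-B,\,A-x,\,I)$. The datum is {\em regular} if $\alpha$ is injective and $\beta$ is surjective at every point.
\end{definition}

The cohomology of \eqref{monad} for a regular datum is a vector bundle $E$ of rank $r$, trivialised on $\ell$, with $c_1=0$, $c_2=k$ and $H^1(E(-2))=0$. The group $GL(U)$ acts freely on regular data, and the quotient is the moduli space of framed instantons \cite{Don,FJ}. One reads off from \eqref{monad} that $H^0(E)=\{w\in W;\; Iw\equiv 0\}$. If $r=2$ and this space vanishes, then $E$ is stable, and the Riemann--Roch theorem gives
\begin{equation}\dim T_E\sI(k)=h^1(\End E)=8k-3+h^2(\End E).\label{RR}\end{equation}

\subsection{The normal bundle}
The moduli spaces of framed bundles on the planes through $\ell$ are the fibres of a twistor space $Z\to\oP^1$, and $E$ defines a section of $Z$. The normal bundle $\sN$ of this section is the middle cohomology of the following complex $\sK^0\to\sK^1\to\sK^2$ on $\oP^1$:
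$$\End U\otimes\sO\to\bigl((\End U)^{\oplus 2}\oplus\Hom(W,U)\oplus\Hom(U,W)\bigr)\otimes\sO(1)\to\End U\otimes\sO(2).$$
The first map is the infinitesimal action of $GL(U)$ and the second one is the linearisation of $[A,B]+IJ$. Regularity implies that they are, respectively, injective and surjective on each fibre (cf.\ \cite[Ch.~2 and 3]{Nak}).

\begin{proposition} $H^2(\End E)\simeq\Coker\bigl(H^0(\sK^1)\to H^0(\sK^2)\bigr)\simeq H^1(\oP^1,\sN)$.\label{H2}
\end{proposition}
\begin{proof} The second isomorphism holds because $H^1(\sK^i)=0$ for all $i$. For the first one, let $\sH^\bullet$ be the complex of endomorphisms of \eqref{monad}. Its only cohomology sheaf is $\End E$, and $\sH^p$, $|p|\leq 2$, is a sum of copies of $\sO_{\oP^3}(p)$. Hence $H^2(\End E)$ is the cokernel of
$$d(\alpha',\beta')=\beta\alpha'+\beta'\alpha,$$
where $\alpha'=(\alpha'_1,\alpha'_2,\alpha'_3)^T$ and $\beta'=(\beta'_1,\beta'_2,\beta'_3)$ are arbitrary matrices of linear forms on $\oP^3$. Using the terms $y\alpha'_1-x\alpha'_2$ of $\beta\alpha'$, we can represent each class in the cokernel by a matrix independent of $x,y$, i.e.\ by a section of $\sK^2$.

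Suppose that $d(\alpha',\beta')$ is independent of $x,y$. Then $(\alpha',\beta')|_\ell$ is a $1$-cocycle of the complex $H^0(\ell,\sH^\bullet)$, whose first cohomology is $H^1(\ell,\End E)=0$. After subtracting a coboundary we may therefore assume that $\alpha'$ and $\beta'$ depend only on $z_0,z_1$. The coefficients of $x$ and $y$ now give $\beta_1'=-\alpha_2'$ and $\beta_2'=\alpha_1'$. Thus
$$d(\alpha',\beta')=[\alpha_1',B]+[A,\alpha_2']+I\alpha_3'+\beta_3'J,$$
which is the general element of the image of $H^0(\sK^1)$.
\end{proof}

\begin{remark} If $\sN$ is globally generated, then it is a Steiner bundle:
$$0\to H^0(\sN(-1))\otimes\sO(-1)\to H^0(\sN)\otimes\sO\to\sN\to0.$$
By \cite[\S1.1]{BP} the nearby sections then form a manifold with an integrable $2$-Kronecker structure. This is the case for instantons coming from $S^4$, where $\sN$ is a sum of copies of $\sO(1)$. We are looking, instead, for sections whose normal bundle has a summand of degree at most $-2$.
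\end{remark}

\begin{example} In rank $4$ such sections are easy to find. Take $B=0$, $I=(I_1,I_2,0,0)$ and $J=(0,0,J_3,J_4)^T$. The ADHM equation then holds for arbitrary pencils $A,I_1,I_2,J_3,J_4$. The triples consisting of a matrix and two vectors, which are both annihilated by one of its left eigenvectors, form a cone of codimension $2$. A general pencil $(A,I_1,I_2)$ avoids this cone, and so does a general $(A^T,J_3^T,J_4^T)$. Hence a general datum of this form is regular. We obtain a family of framed instantons of dimension $2k^2+8k-k^2$, which exceeds $4rk=16k$ as soon as $k\geq 9$.\label{rank4}
\end{example}

From now on $r=2$.

\section{Chains of Kronecker modules}

\subsection{Legs}
A pencil is the same thing as a $2$-Kronecker module. As in \cite{BP}, we are interested in those which are injective at every $\zeta\in\oP^1$.

\begin{definition} A {\em leg} of length $m$ consists of vector spaces $U_t$ of dimension $t$, $1\leq t\leq m$, and pencils $a_t:U_t\to U_{t+1}$, $b_t:U_{t+1}\to U_t$, $1\leq t<m$, such that $a_t$ and $b_t^T$ are injective at every $\zeta$, and
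$$b_ta_t=Y_t\quad(t<m),\qquad\text{where}\quad Y_1=0,\quad Y_{t+1}=a_tb_t.$$
\end{definition}

Let $\pi$ be the projection from the total space of $\sO(2)$ onto $\oP^1$, and $\eta$ the tautological section of $\pi^\ast\sO(2)$. Denote by $Z_t$ the multiple curve $\eta^t=0$. Its dualising sheaf is $\sO(2t-4)$. The following is a version of the usual correspondence between matrix polynomials and line bundles \cite{Bea}.

\begin{lemma} Isomorphism classes of legs of length $m$ correspond to line bundles $\Lambda$ on $Z_m$ such that $H^\ast(Z_t,\Lambda(t-2))=0$ for $1\leq t\leq m$. We have $U_t\otimes\sO=\pi_\ast\bigl(\Lambda(t-1)|_{Z_t}\bigr)$, $b_t$ is the restriction, and $a_t$ is the multiplication by $\eta$.\label{legs}
\end{lemma}
\begin{proof} Since $Y_{t+1}^l=a_tY_t^{l-1}b_t$, we have $Y_t^{t-1}\neq0=Y_t^t$ at every $\zeta$. Hence $U_t\otimes\sO$, with $\eta$ acting as $Y_t$, is a line bundle $\sL_t$ on $Z_t$. The surjection $b_t$ commutes with $\eta$ and induces $\sL_{t+1}|_{Z_t}\simeq\sL_t(1)$. We put $\Lambda=\sL_m(1-m)$. The description of $a_t$ follows from $a_tb_t=\eta$. Conversely, the vanishing condition says that $\pi_\ast\bigl(\Lambda(t-1)|_{Z_t}\bigr)$ is trivial, and the two maps in the statement satisfy the axioms of a leg.
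\end{proof}

\subsection{Spectral polynomials}
Let $\oD=\{|\zeta|<1\}$ and $\oD'=\oP^1\backslash\overline{\oD}$.

\begin{definition} A {\em framing} of a leg is a pair of pencils $v:\cx\to U_m$, $\xi:U_m\to\cx$ such that the image of $v$ in $\Coker a_{m-1}$ vanishes only in $\oD$, and the restriction of $\xi$ to $\Ker b_{m-1}$ vanishes only in $\oD'$. We put $X_m=Y_m+v\xi$, and call $R=\det(\eta-X_m)$ the {\em spectral polynomial}.
\end{definition}

Let $\sR$ be the set of polynomials $\eta^m+\sum_{l=1}^m r_l(\zeta)\eta^{m-l}$, $\deg r_l\leq2l$, such that $r_m$ has $m$ zeros in $\oD$ and $m$ zeros in $\oD'$. It is open in an affine space of dimension $m^2+2m$. For $R\in\sR$ let $\Lambda_R$ be the line bundle on $Z_m$ with transition function $\zeta^{-m}R$ over the unit circle. Our convention is that a section of $\Lambda_R^p(d)$ is a pair of holomorphic functions $\phi,\phi'$ on the parts of $Z_m$ lying over $\overline{\oD}$ and $\overline{\oD'}$, with $\phi=\zeta^d(\zeta^{-m}R)^p\phi'$.

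\begin{lemma} The spectral polynomial $R_0$ of a framed leg belongs to $\sR$, and the line bundle of the leg is $\Lambda_{R_0}$. The framed leg extends to a holomorphic family of framed legs, parametrised by all $R$ near $R_0$, in which $R$ is the spectral polynomial.\label{spectral}
\end{lemma}
\begin{proof} We can view $v$ as a section of $\Lambda(m)$. The coefficient of $\eta^{m-1}$ defines a perfect pairing on the fibres of $\pi_\ast\sO_{Z_m}$, and with its help $\xi$ becomes a section of $\Lambda^{-1}(m)$. Then $\xi Y_m^lv$ is the coefficient of $\eta^{m-1-l}$ in the product $v\cdot\xi\in H^0(Z_m,\sO(2m))$. Therefore
$$R_0=\eta^m\bigl(1-\xi(\eta-Y_m)^{-1}v\bigr)=\eta^m-v\cdot\xi.$$
By the definition of a framing, the sections $v$ and $\xi$ vanish only over $\oD$ and $\oD'$, respectively. Hence $R_0\in\sR$, and $v$ and $v/R_0$ are frames of $\Lambda(m)$ over $\overline{\oD'}$ and $\overline{\oD}$. This gives $\Lambda\simeq\Lambda_{R_0}$.

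For $R$ near $R_0$ the bundle $\Lambda_R$ still satisfies the vanishing conditions of Lemma \ref{legs}, and so it defines a holomorphic family of legs. We frame them by the sections $v=(R,1)$ and $\xi=-(1,\zeta^{-2m}R)$. The above formula shows that the spectral polynomial is $R$.
\end{proof}

Fix an integer $K$ with $5\leq K\leq m$. For $R\in\sR$ and $|\zeta|=1$ expand
$$\log\frac{R(\eta,\zeta)}{R(0,\zeta)}=\sum_{l\geq1}g_l(\zeta)\eta^l.$$
Let $\kappa(R)\in\cx^d$, $d=(K-1)^2$, be the collection of the Laurent coefficients of $\zeta^{-1},\dots,\zeta^{1-2l}$ in $g_l$, for $1\leq l\leq K-1$. The same definition makes sense for every $m\geq 1$, and $\kappa(RR')=\kappa(R)+\kappa(R')$. The exponential map identifies the group of line bundles of degree $0$ on $Z_K$ with $\bigoplus_{l=1}^{K-1}H^1(\sO(-2l))=\cx^d$. Since $\zeta^{-m}R(0,\zeta)$ has winding number $0$, the class of $\Lambda_R|_{Z_K}$ is $\kappa(R)$.

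\subsection{Closed chains}

\begin{definition} A {\em chain} of length $n$, $m<n\leq\infty$, consists of a framed leg of length $m$, of $m$-dimensional spaces $U_t$, $m<t\leq n$, and of pencils $a_t:U_t\to U_{t+1}$, $b_t:U_{t+1}\to U_t$, $m\leq t<n$, such that
$$b_ta_t=X_t,\qquad\text{where}\quad X_{t+1}=a_tb_t.$$
We require that $\det a_t$ vanish only in $\oD$, and $\det b_t$ only in $\oD'$. A chain of finite length is {\em closed} if one of the following holds:
\begin{itemize}
\item[(0)] $X_n$ is symmetric in some basis of $U_n$;
\item[(1)] $X_n=b_na_n$ for symmetric pencils $a_n:U_n\to U_n^\ast$, $b_n:U_n^\ast\to U_n$, whose determinants vanish only in $\oD$ and $\oD'$, respectively.
\end{itemize}
We put $\nu=2n$ in the first case and $\nu=2n+1$ in the second one.
\end{definition}

All $X_t$ have characteristic polynomial $R$. The equations of a chain are a form of the discrete Nahm equations \cite{BA,MS}, and the step $ba\mapsto ab$ is the refactorisation of Moser and Veselov \cite{MV}.

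A closed chain can be doubled. We put $U_{\nu-t}=U_t^\ast$, $a_{\nu-t-1}=a_t^T$ and $b_{\nu-t-1}=b_t^T$, where in case (0) the basis is used to identify $U_n$ with $U_n^\ast$. Let
$$U=\bigoplus_{t=1}^{\nu-1}U_t,\quad A=\bigoplus a_t,\quad B=\bigoplus b_t,\quad I=(v,\,-\xi^T),\quad J=(\xi,\,v^T)^T.$$
We give the two basis vectors of $W=\cx^2$ the degrees $m$ and $\nu-m$.

\begin{proposition} This is a regular ADHM datum. It defines an instanton bundle $E$ of charge $k=m(\nu-m)$.\label{double}
\end{proposition}
\begin{proof} The ADHM equation on $U_t$, $t<\nu/2$, is the equation of the chain, and on $U_{\nu-t}$ it is its transpose. On $U_n$, in case (0), it is the symmetry of $X_n$. Adding the dimensions gives $\dim U=m(\nu-m)$.

Since $\beta^T$ agrees with $\alpha$ up to isomorphisms, it is enough to check that $\alpha$ is injective. This is clear on $\ell$. The operators $A(\zeta)$ and $B(\zeta)$ are nilpotent, so it remains to show that $A(\zeta),B(\zeta),J(\zeta)$ have no common kernel on any $U_t$. If $t<m$, then $A$ is injective on $U_t$, and if $t>\nu-m$, then $B$ is. If $m<t<\nu-m$, then one of them is invertible, because $\oD\cap\oD'=\emptyset$. On $U_m$ the map $a_m$ is invertible for $\zeta\notin\oD$, while for $\zeta\in\oD$ the covector $\xi$ does not vanish on $\Ker b_{m-1}$. On $U_m^\ast$ the map $b_m^T$ is invertible for $\zeta\notin\oD'$, while for $\zeta\in\oD'$ the vector $v$ spans $\Coker a_{m-1}$.

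Finally $H^0(E)=0$, since $v$ and $\xi^T$ are nonzero and lie in different summands of $U$.
\end{proof}

\subsection{A summand of the normal bundle}
The grading of $U$ and $W$ splits the complex $\sK$ into a direct sum $\bigoplus_e\sK_e$, where $\sK_e^0$ and $\sK_e^2$ consist of endomorphisms of degree $e$.

\begin{proposition} Let $E$ arise from a closed chain whose leg has line bundle $\Lambda$, and let $1\leq l\leq m$. The summand of $\sN$ given by $\sK_{l-\nu}$ is $\pi_\ast\bigl(\Lambda^2(l)|_{Z_l}\bigr)$. Consequently $H^1(Z_l,\Lambda^2(l))$ is a direct summand of $H^2(\End E)$.\label{summand}
\end{proposition}
\begin{proof} We have $\Hom(U_{\nu-t'},U_t)=U_t\otimes U_{t'}$. Hence the endomorphisms of $U$ of degree $l-\nu$ form the space $V_l=\bigoplus_{t+t'=l}U_t\otimes U_{t'}$. The commutators with $A$ and $B$ act on it as $a\otimes1-1\otimes a$ and $b\otimes1-1\otimes b$. Since $l\leq m$, there are no maps of degree $l-\nu$ between $W$ and $U$. Thus $\sK_{l-\nu}$ is the Koszul complex of these two operators:
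\begin{equation} V_l\otimes\sO\to(V_{l+1}\oplus V_{l-1})\otimes\sO(1)\to V_l\otimes\sO(2).\label{koszul}\end{equation}
It involves only the spaces $U_t$ with $t\leq l$, and these belong to the leg.

Let $S$ be the sheaf of algebras on $\oP^1$ formed by polynomial functions on the total space of $\sO(1)\oplus\sO(1)$. Denote the tautological sections by $x,y$, give them degrees $1,-1$, and put $\eta=xy$. The component of degree $t$ of the $S$-module $L_0=S[y^{-1}]/S$ is zero for $t\leq0$, and for $t\geq1$ it is $\pi_\ast\sO_{Z_t}(t)$, generated by $y^{-t}$. Extend $\Lambda$ in any way to the formal neighbourhood of $Z_1$, and put $L=L_0\otimes\Lambda(-1)$. By Lemma \ref{legs}, the components of $L$ of degree $t\leq m$ are $U_t\otimes\sO$, with $x$ and $y$ acting as $a$ and $b$. Therefore \eqref{koszul} is the part of degree $l$ of the Koszul complex computing $\Tor^S_\ast(L,L)\otimes\sO(2)$.

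The flat resolution $0\to S\to S[y^{-1}]\to L_0\to 0$ and the equality $L_0[y^{-1}]=0$ show that $\Tor_1^S(L_0,L_0)=L_0$, and that the other $\Tor$ sheaves vanish. The function $\eta$ acts on $\Tor$ in the same way through either argument, so the transition function of $\Lambda$ acts by its square. Hence $\Tor_1^S(L,L)=L_0\otimes\Lambda^2(-2)$. Taking the part of degree $l$ and twisting by $\sO(2)$ proves the first statement. The second one follows from Proposition \ref{H2}.
\end{proof}

The existence of a leg imposes conditions on $\Lambda$, whereas the normal bundle depends on $\Lambda^2$. This is the source of the singularities.

\begin{example} Let $\kappa_0\in\cx^d$ be the class of the line bundle $\Lambda$ on $Z_K$ with transition function $(1-\eta/\zeta)^{-1/2}$. Then $\Lambda^{-2}(1)$ has the section $(\phi,\phi')=(\zeta-\eta,1)$. Multiplying it by polynomials in $\zeta$ of degree at most $K-5$ and using Serre duality, we get
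\begin{equation} h^1(Z_K,\Lambda^2(K))=h^0(Z_K,\Lambda^{-2}(K-4))\geq K-4.\label{jump}\end{equation}
\label{half}\end{example}

\section{Construction of chains}

\subsection{An infinite chain}
For $c_1,\dots,c_m\in\cx^\ast$ let $\Delta_{ij}$ be the Schur polynomial in $c_1,\dots,c_m$ of the rectangular partition with $i$ rows of length $j$. Thus $\Delta_{0j}=\Delta_{i0}=1$, and $\Delta_{m+1,j}=0$ for $j\geq 1$. If $|c_1|>\dots>|c_m|$, then the expression of $\Delta_{ij}$ as a quotient of alternants shows that
\begin{equation}\lim_{j\to\infty}\Delta_{ij}/(c_1\cdots c_i)^j\quad\text{exists and is nonzero}\qquad(1\leq i\leq m).\label{asym}\end{equation}

\begin{lemma} Given $K$, for every sufficiently large $m$ there exist $c_1,\dots,c_m\in\cx^\ast$ such that $|c_1|>\dots>|c_m|$, all $\Delta_{ij}$ with $1\leq i\leq m$, $j\geq1$ are nonzero, and
$$f(w):=\prod_{i=1}^m(1-w/c_i)\equiv(1-w)^{-1/2}\mod w^K.$$\label{roots}
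\end{lemma}
\begin{proof} Let $\sA_m$ be the affine space of polynomials $f=\sum f_lw^l$ of degree at most $m$ which satisfy the congruence. Assume that $m\geq K+1$. A general $f\in\sA_m$ has $m$ simple roots, as one sees by varying $f_m$. The congruence fixes the first $K-1$ power sums of the $c_i^{-1}$. By the Vandermonde determinant, any two of the roots are then part of a local coordinate system on $\sA_m$. Hence the polynomials with $m$ roots of distinct moduli form a nonempty open subset of $\sA_m$.

Put $T_{ij}(f)=\det(f_{i-p+q})_{1\leq p,q\leq j}$. Up to sign, this is the Schur polynomial of the $i\times j$ rectangle in the reciprocals of the roots, so that $\Delta_{m-i,j}=\pm(c_1\cdots c_m)^jT_{ij}(f)$. By Baire's theorem it suffices to show that no $T_{ij}$, $1\leq i<m$, vanishes identically on $\sA_m$.

If $i\geq K$, then $T_{ij}$ is a monic polynomial in the free coefficient $f_i$. Let $i<K$. Fix $f_\ast\in\sA_{K+1}$ with $K+1$ roots of distinct moduli. By \eqref{asym} there is $j_0$, depending only on $K$ and $f_\ast$, such that $T_{ij}(f_\ast)\neq0$ for all $j\geq j_0$. If $j<j_0$ and $m\geq K+j_0$, we evaluate $T_{ij}$ on the Taylor polynomial of degree $m$ of $(1-w)^{-1/2}$. The hook-content formula \cite[I.3, Ex.~4]{Mac} gives the value $\pm\prod\bigl(\mathrm{content}-\frac12\bigr)/\mathrm{hook}$, the product being over the boxes of the rectangle. This is not zero.
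\end{proof}

We fix such $c_i$ and put $C=\diag(c_1,\dots,c_m)$ and $R_0=\prod(\eta-c_i\zeta)$. Since $\zeta^{-m}R_0$ is a constant multiple of $f(\eta/\zeta)$, we have $\kappa(R_0)=\kappa_0$.

For a quadratic matrix polynomial we write $X=X^{(0)}+X^{(1)}\zeta+X^{(2)}\zeta^2$. Let $\sT$ be the space of those $X$ for which $X^{(1)}$ is diagonal, $X^{(0)}$ has nonzero entries only in the positions $(i,i+1)$, and $X^{(2)}$ only in the positions $(i+1,i)$. The following chain is built from Rutishauser's quotient-difference table \cite{Rut}.

\begin{proposition} There is an infinite chain with spectral polynomial $R_0$ such that, in suitable bases, $X_t\in\sT$ for $t\geq m$ and $X_t\to\zeta C$ as $t\to\infty$.\label{infinite}
\end{proposition}
\begin{proof} For $1\leq i\leq m$ and $j\geq1$ put
$$\gamma_{ij}=\frac{\Delta_{ij}}{\Delta_{i-1,j-1}},\qquad q_{ij}=\frac{\gamma_{i,j+1}}{\gamma_{ij}},\qquad r_{ij}=\frac{\gamma_{i+1,j}}{\gamma_{ij}},$$
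with $\gamma_{m+1,j}=0$, and let $q_{i0}=r_{0j}=0$. The Desnanot--Jacobi identity, applied to the Jacobi--Trudi determinant, gives
$$\Delta_{ij}^2=\Delta_{i,j-1}\Delta_{i,j+1}+\Delta_{i-1,j}\Delta_{i+1,j}.$$
It follows that both $q_{ij}+r_{ij}$ and $q_{i,j-1}+r_{i-1,j}$ are equal to
$$\frac{\Delta_{i-1,j-1}\Delta_{ij}}{\Delta_{i-1,j}\Delta_{i,j-1}},$$
except that the second sum is $0$ for $i=j=1$.

Let $U_t$ have a basis $e_{ij}$, where $1\leq i\leq m$, $j\geq1$ and $m+j-i=t$. Then $\dim U_t=\min(t,m)$. With the convention $e_{m+1,j}=0$, define
$$ae_{ij}=\zeta e_{i,j+1}-r_{i-1,j}e_{i-1,j},\qquad be_{ij}=\zeta e_{i+1,j}+q_{i,j-1}e_{i,j-1}.$$
We compute
\begin{align*}
ba\,e_{ij}&=\zeta^2e_{i+1,j+1}+\zeta(q_{ij}-r_{i-1,j})e_{ij}-r_{i-1,j}q_{i-1,j-1}e_{i-1,j-1},\\
ab\,e_{ij}&=\zeta^2e_{i+1,j+1}+\zeta(q_{i,j-1}-r_{ij})e_{ij}-q_{i,j-1}r_{i-1,j-1}e_{i-1,j-1}.
\end{align*}
The last coefficients both vanish if $i=1$ or $j=1$, and otherwise both equal $-\gamma_{ij}/\gamma_{i-1,j-1}$. Hence $ba-ab=v\xi$, where $v=\zeta e_{11}$ and $\xi=\Delta_{11}e_{11}^\ast$.

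For $t<m$, each of $a_t$ and $b_t^T$ is a $(t+1)\times t$ bidiagonal matrix, with $\zeta$ on one diagonal and nonzero constants on the other. We therefore have a leg. The image of $v$ in $\Coker a_{m-1}$ vanishes only at $0$, and $\xi|_{\Ker b_{m-1}}$ only at $\infty$. For $t\geq m$ we have $\det a_t=\zeta^m$, and $\det b_t$ is a nonzero constant. Thus we have a chain, and $X_t\in\sT$.

By \eqref{asym}, $q_{ij}\to c_i$ and $r_{ij}\to0$ as $j\to\infty$. The diagonal of $X_t$ therefore tends to $\zeta C$, and the products of opposite off-diagonal entries tend to $0$. After rescaling the bases, $X_t\to\zeta C$. In particular the spectral polynomial is $R_0$.
\end{proof}

\subsection{Refactorisation}

\begin{lemma} Let $a,b$ be pencils of $m\times m$ matrices whose determinants have no common zero on $\oP^1$. Every quadratic matrix polynomial near $ba$ is a product of pencils near $b$ and $a$, which can be chosen to depend on it holomorphically.\label{factor}
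\end{lemma}
\begin{proof} At each point one of $a,b$ is invertible. Hence the sequence
$$0\to\End\cx^m\otimes\sO\to(\End\cx^m)^{\oplus2}\otimes\sO(1)\to\End\cx^m\otimes\sO(2)\to0,$$
with maps $g\mapsto(ga,-bg)$ and $(a',b')\mapsto b'a+ba'$, is exact. It remains exact on global sections, and so multiplication is a submersion at $(a,b)$.
\end{proof}

Near $\zeta C$ we can normalise the factors. For $a=\zeta-F$ and $b=G+\zeta H$ we have
\begin{equation} ba=-GF+\zeta(G-HF)+\zeta^2H,\qquad ab=-FG+\zeta(G-FH)+\zeta^2H.\label{ab}\end{equation}
Thus $(F,G,H)\mapsto ba$ is a local isomorphism at $(0,C,0)$.

Let $\sX$ be the space of quadratic matrix polynomials $X$ with $X^{(1)}$ diagonal. Fix a diagonal square root of $C$. For $X=ba\in\sX$ near $\zeta C$ put
$$\Phi(X)=C^{1/2}g\,ab\,g^{-1}C^{-1/2}\in\sX,$$
where $g$ is the unique matrix near $1$, with all diagonal entries equal to $1$, which diagonalises $(ab)^{(1)}$. We absorb the conjugations into the factors. An orbit of $\Phi$ which stays near $\zeta C$ then prolongs any chain ending at its initial point.

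We use the following coordinates on $\sX$: $p$ is the diagonal part of $X-\zeta C$, and
$$s=\bigl(X^{(0)}_{ij},X^{(2)}_{ji}\bigr)_{i<j},\qquad u=\bigl(X^{(0)}_{ji},X^{(2)}_{ij}\bigr)_{i<j}.$$
Each of $s,u$ has $m^2-m$ components, and $|\cdot|$ will denote the maximum norm. Diagonal polynomials are fixed by $\Phi$. By \eqref{ab}, to first order at $\zeta C$ we have $g=1$, and $\Phi$ conjugates $X^{(0)}$ by $C^{-1/2}$ and $X^{(2)}$ by $C^{1/2}$. Therefore
\begin{equation}\Phi(p,s,u)=(p,\Gamma s,\Gamma^{-1}u)+\Xi(p,s,u),\qquad\Xi(p,0,0)=0,\quad d\Xi(0)=0.\label{Phi}\end{equation}
Here $\Gamma$ is diagonal with entries $(c_j/c_i)^{1/2}$, $i<j$, so that $\|\Gamma\|<1$. The space $\sT$ lies in $\{u=0\}$. It is preserved by $\Phi$: a point of $\sT$ has $F$ superdiagonal, $G$ diagonal and $H$ subdiagonal, and then $ab\in\sT$.

Each of the two closing conditions is satisfied on a graph
\begin{equation} u=\sigma(p,s),\qquad\sigma(p,0)=0,\quad\|\partial_s\sigma(0)\|\leq1.\label{sigma}\end{equation}
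For (0) we take $u=s$. For (1) we take the polynomials $X=g\,ba\,g^{-1}$, where $F$ and $H$ are symmetric, $G$ is diagonal, and $g$ diagonalises $(ba)^{(1)}$, with the same normalisation as before. They satisfy (1) with $a_n=(g^T)^{-1}ag^{-1}$ and $b_n=gbg^T$. To first order $X^{(0)}=-CF$, $X^{(1)}=G$ and $X^{(2)}=H$. Hence they form a graph as in \eqref{sigma}, and $\partial_s\sigma(0)$ is diagonal with entries $c_j/c_i$, $i<j$, and $1$.

We now solve a boundary value problem of the type introduced by Shilnikov \cite{Shi}. Fix $\sigma$, and fix $\theta$ with $\|\Gamma\|<\theta<1$.

\begin{lemma} Let $\delta>0$ be sufficiently small. For every $N\in\oN\cup\{\infty\}$ and $|p_0|,|s_0|<\delta$ there is a unique orbit $(p_t,s_t,u_t)$, $0\leq t\leq N$, of $\Phi$ such that
$$|p_t|\leq2\delta,\qquad|s_t|,|u_t|\leq2\delta\theta^t,\qquad\text{and}\quad u_N=\sigma(p_N,s_N)\enskip\text{if $N<\infty$}.$$
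It depends holomorphically on $(p_0,s_0)$. If we write $u_0=h_N(p_0,s_0)$, then $h_N\to h_\infty$ locally uniformly, and $h_\infty(p_0,s_0)=0$ whenever $(p_0,s_0,0)\in\sT$.\label{BVP}
\end{lemma}
\begin{proof} Write $\Xi_\tau=(\Xi^p_\tau,\Xi^s_\tau,\Xi^u_\tau)$ for the value of $\Xi$ at the $\tau$-th point. The required orbits are the solutions of
\begin{gather*}
p_t=p_0+\sum_{\tau<t}\Xi^p_\tau,\qquad s_t=\Gamma^ts_0+\sum_{\tau<t}\Gamma^{t-1-\tau}\Xi^s_\tau,\\
u_t=\Gamma^{N-t}\sigma(p_N,s_N)-\sum_{t\leq\tau<N}\Gamma^{\tau+1-t}\Xi^u_\tau,
\end{gather*}
where the term with $\sigma$ is omitted if $N=\infty$. In the linear part of $\sigma$ we replace $s_N$ by the right-hand side of the second equation.

Consider the ball of radius $2\delta$ for the norm $\sup_t\max(|p_t|,\theta^{-t}|s_t|,\theta^{-t}|u_t|)$. By \eqref{Phi}, $\Xi_\tau$ has size $O(\delta^2\theta^\tau)$ and Lipschitz constant $O(\delta\theta^\tau)$ on this ball. By \eqref{sigma}, the same holds for the nonlinear part of $\sigma$, with $\tau=N$. Summing geometric series, we find that the right-hand side is a constant term of norm less than $\delta$, plus a term of norm $O(\delta^2)$ with Lipschitz constant $O(\delta)$. These estimates are uniform in $N$. The contraction principle gives existence, uniqueness and holomorphic dependence.

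Any subsequential limit of these orbits as $N\to\infty$ is an infinite orbit with the same bounds. By uniqueness $h_N\to h_\infty$ pointwise, and by Montel's theorem locally uniformly. Finally, an orbit starting in $\sT$ has $u_t=0$, $|s_{t+1}|\leq\theta|s_t|$ and $|p_{t+1}-p_t|=O(\delta|s_t|)$. It is therefore the orbit given by the lemma for $N=\infty$.
\end{proof}

\subsection{Reducible spectral curves}
Let $\sQ$ be the set of quadratic polynomials $c(\zeta-\rho)(1-\rho'\zeta)$, where $c\neq0$ and $|\rho|,|\rho'|<1$. It is a connected $3$-dimensional manifold. The next lemma is proved by a dimension count familiar from the work of Birch \cite{Bir}.

\begin{lemma} If $m\geq2d$, then every fibre of the map
$$\sQ^m\to\cx^d,\qquad(\eta_1,\dots,\eta_m)\mapsto\kappa\Bigl(\prod(\eta-\eta_i)\Bigr),$$
has dimension at most $3m-d$.\label{fibre}
\end{lemma}
\begin{proof} The map is $\sum\kappa_1(\eta_i)$, where the components of $\kappa_1(\eta_i)$ are the coefficients of $\zeta^{-l+e}$ in $-\eta_i^{-l}/l$, for $1\leq l<K$ and $|e|<l$. None of them vanishes identically, as we see by setting $\rho=0$ or $\rho'=0$. They have pairwise distinct weights $(-l,e)$ under the rescaling of $c$ and the rotation of $\zeta$, and $l\neq 0$. Hence $\lambda\circ\kappa_1$ is nonconstant for every nonzero linear form $\lambda$, and its critical set has dimension at most $2$.

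At a critical point of our map there is a $[\lambda]\in\oP^{d-1}$ such that each $\eta_i$ is critical for $\lambda\circ\kappa_1$. The critical locus has therefore dimension at most $2m+d-1<3m-d$. Outside it the fibres have dimension $3m-d$.
\end{proof}

\section{Singular points of $\sI(k)$}

\begin{theorem} For every $h\geq1$ there is an $m_0$ with the following property. If $m\geq m_0$ and $k$ is a sufficiently large multiple of $m$, then the scheme $\sI(k)$ has a singular point $E$ with
$$\dim T_E\sI(k)\geq8k-3+h.$$
In particular, the integers $k$ for which $\sI(k)$ is smooth form a set of density zero.\label{main}
\end{theorem}
\begin{proof} Put $K=h+4$ and $d=(K-1)^2$. Let $m\geq2d$ be large enough for Lemma \ref{roots}, and choose the $c_i$ accordingly. Fix one of the two closing conditions, and let $\delta$ be as in Lemma \ref{BVP}. We take $\delta$ so small that, on the ball of radius $2\delta$ in $\sX$, the diagonal entries of $X$ belong to $\sQ$ and the factors used above satisfy the determinant conditions of a chain.

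Truncate the chain of Proposition \ref{infinite} at a length $n_0$ for which $X_{n_0}$ has $|p|,|s|<\delta$. By Lemmas \ref{spectral} and \ref{factor}, it extends to a holomorphic family of chains of length $n_0$, parametrised by their spectral polynomial $R$ in a neighbourhood $\Omega$ of $R_0$. After a holomorphic change of basis and after shrinking $\Omega$, the polynomial $X_{n_0}(R)$ lies in $\sX$ and has coordinates $p(R),s(R),u(R)$ with $|p(R)|,|s(R)|<\delta$. For $N\in\oN\cup\{\infty\}$ define
$$\Psi_N:\Omega\to\cx^{m^2-m}\times\cx^d,\qquad\Psi_N(R)=\bigl(u(R)-h_N(p(R),s(R)),\;\kappa(R)\bigr).$$
If $N$ is finite and the first component of $\Psi_N(R)$ vanishes, then Lemma \ref{BVP} prolongs the chain to a closed chain of length $n_0+N$. Proposition \ref{double} then yields an instanton $E_R$, which depends continuously on $R$.

We have $\Psi_\infty(R_0)=(0,\kappa_0)$, since $X_{n_0}(R_0)\in\sT$. If $\Psi_\infty(R)=(0,\kappa_0)$, then the orbit of $X_{n_0}(R)$ converges to a diagonal polynomial. As $\Phi$ preserves the characteristic polynomial, $R=\prod(\eta-\eta_i)$ with $\eta_i\in\sQ$. By Lemma \ref{fibre}, the fibre of $\Psi_\infty$ over $(0,\kappa_0)$ has dimension at most
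$$3m-d=\dim\Omega-(m^2-m+d).$$
We can therefore choose an affine subspace $\Pi$ through $R_0$, of dimension $m^2-m+d$, on which $R_0$ is an isolated solution of $\Psi_\infty=(0,\kappa_0)$. Since $\Psi_N\to\Psi_\infty$ locally uniformly, Rouch\'e's theorem in several variables gives, for every large $N$, an isolated solution $R_N\in\Pi$ of $\Psi_N=(0,\kappa_0)$.

Let $E=E_{R_N}$. The line bundle of its leg has class $\kappa_0$ on $Z_K$. By Proposition \ref{summand} and \eqref{jump}, $h^2(\End E)\geq K-4=h$, and \eqref{RR} gives the bound on the tangent space. The charge of $E$ is $m(\nu-m)$, where $\nu=2(n_0+N)$ or $2(n_0+N)+1$ according to the closing condition. Thus all large multiples of $m$ occur.

We now show that $E$ is a singular point. Consider the set of classes in $\cx^d$ whose line bundle $\Lambda$ satisfies $H^1(Z_K,\Lambda^2(K))=0$. It is Zariski open. It contains $\kappa_0/2$, because $\Lambda_{R_0}(K-2)$ has no cohomology on $Z_K$ by Lemma \ref{legs}. Hence it is dense. The map $\Psi_N|_\Pi$ is open at $R_N$, since it is a map between manifolds of equal dimension and $R_N$ is isolated in its fibre. Consequently there are $R$ arbitrarily close to $R_N$ with $\Psi_N(R)=(0,\kappa)$ and $\kappa$ in this dense set.

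By Proposition \ref{H2}, $H^2(\End E_R)$ is the direct sum of the cokernels of the maps $H^0(\sK^1_e)\to H^0(\sK^2_e)$. The dimension of each cokernel is upper semicontinuous in $R$. The one with $e=K-\nu$ is nonzero at $R_N$, and it vanishes at the points $R$ just found. So there are instantons arbitrarily close to $E$ at which the tangent space of $\sI(k)$ is smaller than at $E$. This cannot happen at a smooth point.

Finally, for each $M$, the scheme $\sI(k)$ is singular for all large $k$ with a prime factor in $[m_0,M]$. The integers without such a factor have density $\prod(1-1/q)$, where $q$ runs over the primes in $[m_0,M]$. This product tends to $0$ as $M\to\infty$.
\end{proof}

\begin{remark} The section in Example \ref{half} shows that the normal bundle of the twistor section of $E$ has a direct summand of degree at most $3-K$. There is thus no bound, independent of the charge, on how far these normal bundles are from the Steiner bundles of \cite{BP}.
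\end{remark}

\begin{remark} The theorem is compatible with the irreducibility of $\sI(k)$ \cite{Tik}, which we have not used. Our proof is not effective, and it does not identify the smallest $k\geq6$ for which $\sI(k)$ is singular. It also produces only composite charges, so we do not know whether $\sI(k)$ is singular for every sufficiently large $k$.
\end{remark}

\end{document}
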